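# Small subspaces of $L_p$: a sharp dichotomy, and a complemented subspace of $L_6$ without an unconditional basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haydon, Odell and Schlumprecht proved that a subspace $X$ of $L_p$, $2<p<\infty$, either embeds into $\ell_p\oplus\ell_2$ or contains $\ell_p(\ell_2)$. We prove the sharp quantitative form of this theorem. The least distortion of $X$ in $\ell_p\oplus\ell_2$ has order $(1+m)^{1/2-1/p}$, where $m$ is the largest integer for which $X$ contains an almost isometric, almost optimally complemented copy of $\ell_p^m(\ell_2)$. We also answer both parts of their main open problem on small $\mathcal L_p$-spaces. For $1<s<2$, every $\mathcal L_s$-subspace of $\ell_s\oplus\ell_2$ is isomorphic to $\ell_s$ or $\ell_s\oplus\ell_2$. In contrast, $\ell_6\oplus\ell_2$ has an $\mathcal L_6$-subspace with no unconditional basis.

## 1. Known results and new results

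Spaces are real unless stated otherwise, $L_p=L_p[0,1]$, and $\ell_p\oplus\ell_2$ has the maximum norm. Throughout,
$$2<p<\infty,\qquad r=p/2,\qquad \alpha=\tfrac12-\tfrac1p=\tfrac1{2r'}.$$
We write $\gamma_p$ for the $L_p$-norm of a standard Gaussian variable. Constants $c_p,C_p>0$ depend only on $p$ and may change from line to line. As in [HOS], an $\mathcal L_s$-space is a non-Hilbertian space isomorphic to a complemented subspace of $L_s$.

For a finite or infinite sequence $w\subset(0,1]$, let $X_{p,w}$ have the norm $\max\{\|a\|_p,\|(w_ja_j)\|_2\}$. Rosenthal [R] proved that $X_{p,w}$ is $C_p$-isomorphic to a $C_p$-complemented subspace of $L_p$. All such spaces with $w_j\to0$ and $\sum w_j^{2p/(p-2)}=\infty$ are isomorphic, and are denoted by $X_p$.

### Previous results

Continuing work of Kadec–Pełczyński [KP] and Johnson–Odell [JO1], Haydon, Odell and Schlumprecht [HOS] proved the following. If $X\subset L_p$ does not embed into $\ell_p\oplus\ell_2$, then it contains a $(1+\varepsilon)$-copy of $\ell_p(\ell_2)$ which is $(1+\varepsilon)\gamma_p$-complemented in $L_p$.

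Let $c(X)\in[1,\infty]$ be the infimum of the distortions of embeddings of $X$ into $\ell_p\oplus\ell_2$. In [HOS, §7.2] it is observed that $c(\ell_p^m(\ell_2))\ge m^\alpha$, and two candidate uniform versions of the dichotomy are refuted.

Johnson and Odell [JO2] classified the small $\mathcal L_p$-spaces **that have an unconditional basis**:

- Such a subspace of $\ell_p\oplus\ell_2$ is isomorphic to $\ell_p$, $\ell_p\oplus\ell_2$ or $X_p$.
- For $1<s<2$, such an $\mathcal L_s$-subspace of $\ell_s\oplus\ell_2$ is isomorphic to $\ell_s$ or $\ell_s\oplus\ell_2$.

Removing the basis hypothesis from these statements is the final problem of [HOS], parts (a) and (b) respectively. It is called there "the main open problem for small $\mathcal L_p$ spaces". Every $\mathcal L_p$-space has a basis [JRZ], and [HOS, §8] also records as open whether it must have an unconditional one. I know of no later solution of these problems.

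### New results

**Theorem A.** *For $0<\varepsilon<1$ there is $C=C(p,\varepsilon)$ such that, for every infinite-dimensional subspace $X\subset L_p$ and every $m\ge1$, at least one of the following holds.*

1. *$c(X)\le Cm^{1/2-1/p}$.*
2. *$X$ contains a subspace which is $(1+\varepsilon)$-isomorphic to $\ell_p^m(\ell_2)$ and $(1+\varepsilon)\gamma_p$-complemented in $L_p$.*

*This is sharp for every $X$. If $m_\varepsilon(X)\in\{0,1,\dots,\infty\}$ is the supremum of the $m$ satisfying (2), then*
$$\tfrac12\max\{1,m_\varepsilon(X)\}^{\alpha}\le c(X)\le C\,(1+m_\varepsilon(X))^{\alpha}.$$

The theorem of [HOS] is the endpoint $m=\infty$. Theorem A determines $c(X)$, up to a constant, whenever it is finite.

**Theorem B.** *If $X\subset L_p$ is isomorphic to a quotient of $\ell_p\oplus\ell_2$, then $X=X_0\oplus H$, where $X_0$ embeds into $\ell_p$ and $H$ is isomorphic to a Hilbert space. Either summand may be finite-dimensional. Consequently, for $1<s<2$, every $\mathcal L_s$-subspace of $\ell_s\oplus\ell_2$ is isomorphic to $\ell_s$ or $\ell_s\oplus\ell_2$.*

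**Theorem C.** *Rosenthal's space $X_6$ has a complemented subspace with no unconditional basis. Hence $\ell_6\oplus\ell_2$ has an $\mathcal L_6$-subspace isomorphic to none of $\ell_6$, $\ell_6\oplus\ell_2$, $X_6$. Moreover, $L_6$ and $L_{6/5}$ have complemented subspaces with no unconditional basis.*

Thus part (b) of the problem has a positive answer. Part (a) and the unconditional basis question have negative answers. The counterexample is specific to the exponent $6$, and I do not decide what happens for other $p>2$. Its one deep input is the Ramanujan bound over function fields, stated in §4.1.

## 2. Proof of Theorem A

Following [HOS], let $V=V(X)\subset L_r$ consist of all weak limits of sequences $(x_n^2)$, where $(x_n)\subset X$ is weakly null. Define
$$\kappa(X)^2=\sup\left\{\frac{\sum_{i=1}^n\|v_i\|_r}{\|\sum_{i=1}^n v_i\|_r}:\ n\ge1,\ v_i\in V\setminus\{0\}\right\},$$
with $\kappa(X)=1$ if $V=\{0\}$.

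### 2.1. The embedding

The next result is the embedding of [HOS] with an optimal change of density. We give a direct blocking proof in order to control the constant.

**Proposition 2.1.** $c(X)\le C_p\kappa(X)$.

*Proof.* Assume $\kappa=\kappa(X)<\infty$. Every convex combination of unit vectors of $V$ has norm at least $\kappa^{-2}$. By separation there is $\phi\ge0$ with $\|\phi\|_{r'}\le1$ and
$$\|v\|_r\le\kappa^2\int\phi v\qquad(v\in V).$$
Put $\langle x,y\rangle_\phi=\kappa^2\int\phi xy$ and $|x|_\phi=\langle x,x\rangle_\phi^{1/2}$. Then $|x|_\phi\le\kappa\|x\|_p$.

There are $0<c_0\le1\le C_0$, depending only on $p$, such that for real $a,b$
$$c_0|b|^p\le|a+b|^p-|a|^p-p|a|^{p-2}ab\le C_0(|a|^{p-2}b^2+|b|^p).$$
If $y\in B_X$, $(d_n)\subset X$ is weakly null, and $d_n^2\to v$ weakly, then
$$\lim\int|y|^{p-2}d_n^2\le\|v\|_r\le\lim|d_n|_\phi^2.$$
Bounded subsets of $X$ are weakly metrizable. So, given $y\in B_X$ and $\eta>0$, all $d\in2B_X$ in some weak neighbourhood of $0$ satisfy
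$$\begin{gathered}c_0\|d\|^p-\eta\le\|y+d\|^p-\|y\|^p\le C_0(|d|_\phi^2+\|d\|^p)+\eta,\\ |\langle y,d\rangle_\phi|\le\eta.\end{gathered}\tag{2.1}$$
For $y=0$ this holds for all $d$.

Let $E_n$ be the $n$th dyadic conditional expectation, with $E_{-1}=0$. Fix a small $\delta>0$ and put $\delta_j=2^{-j}\delta$. Start with $F_0=\{0\}$, $O_0(0)=X$ and $n_0=t_0(0)=-1$.

At stage $j\ge1$, choose for each $y\in B_X$ an integer $t_j(y)>n_{j-1}$ with $\|y-E_{t_j(y)}y\|\le\delta_j$. Then choose a convex, symmetric, weakly open neighbourhood $O_j(y)$ of $0$ such that:

- $O_j(y)\subset O_{j-1}(y')$ for every $y'\in F_{j-1}$;
- every $d\in2O_j(y)\cap2B_X$ satisfies (2.1) with $\eta=\delta_j$, and $\|E_{t_j(y)}d\|\le\delta_j$.

By weak compactness there is a finite $F_j\subset B_X$ with $B_X\subset\bigcup_{y\in F_j}(y+O_j(y))$. Put $n_j=\max_{y\in F_j}t_j(y)$. Define
$$Sx=\big((E_{n_j}-E_{n_{j-1}})x\big)_{j\ge1},$$
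with the norm of $(\sum_j E_{n_j}L_p)_p$, a space isometric to $\ell_p$.

Let $\|x\|=1$. Choose $y_j\in F_j$ with $x-y_j\in O_j(y_j)$, and write $t_j=t_j(y_j)$. Then $\|E_{t_j}x-y_j\|\le2\delta_j$, so $y_j\to x$ in norm. Also $d_j=y_{j+1}-y_j$ lies in $2O_j(y_j)\cap2B_X$. Summing (2.1) over $j\ge0$ gives
$$\begin{gathered}c_0\sum\|d_j\|^p\le1+2\delta,\qquad \sum|d_j|_\phi^2\le|x|_\phi^2+4\delta,\\ 1\le C_0\sum(|d_j|_\phi^2+\|d_j\|^p)+2\delta.\end{gathered}\tag{2.2}$$

The vectors $e_j=(E_{t_{j+1}}-E_{t_j})x$ satisfy $\sum\|e_j-d_j\|\le8\delta$. Since $t_j\le n_j<t_{j+1}$ and $\|E_b-E_a\|\le2$, the quantities $\|Sx\|$ and $(\sum\|e_j\|^p)^{1/p}$ agree within a factor $4$. For $\delta$ small in terms of $p$, (2.2) therefore gives
$$c_p\le\max\{\|Sx\|,|x|_\phi\}\le C_p\kappa.$$
Thus $x\mapsto(Sx,\kappa\sqrt\phi\,x)\in\ell_p\oplus L_2$ is the required embedding. ∎

### 2.2. Selecting almost disjoint variances

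**Lemma 2.2.** *For $0<\eta<1$ there is $K=K(p,\eta)$ with the following property. If $\kappa(X)>Km^\alpha$, there are unit vectors $v_1,\dots,v_m\in V$, a partition $A_1,\dots,A_m$ of $[0,1]$ into finite unions of dyadic intervals, and measurable functions $\lambda_i\ge1/(2m)$ with $\sum\lambda_i\le1$, such that*
$$\int_{A_i^c}\lambda_i^{1-r}v_i^r<\eta\qquad(1\le i\le m).\tag{2.3}$$

*Proof.* By the definition of $\kappa$, there is a finitely valued random unit vector $v$ of $V$ whose mean $\bar v$ satisfies
$$\theta:=2m\|\bar v\|_r^{r'}<2K^{-2r'}.$$
Take independent copies $v_1,\dots,v_{2m}$ and put $s_i=\sum_{j\ne i}v_j$. We claim that
$$\mathbb E\int s_i^{r-1}v_i=\int\bar v\,\mathbb Es_i^{r-1}\le C_p(\theta^{r-1}+\theta).\tag{2.4}$$

For $r\le2$, Jensen's inequality gives $\mathbb Es_i^{r-1}\le(2m\bar v)^{r-1}$, which suffices. For $r>2$, Rosenthal's inequality for nonnegative variables [R] gives, pointwise,
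$$\mathbb Es_i^{r-1}\le C_p\big((2m\bar v)^{r-1}+2m\,\mathbb Ev^{r-1}\big).$$
Two applications of Hölder's inequality give
$$\int\bar v\,\mathbb Ev^{r-1}\le\int\bar v^{\,r'}(\mathbb Ev^r)^{(r-2)/(r-1)}\le\|\bar v\|_r^{r'}.$$
This proves (2.4).

If $K$ is large, some realization has at least $m$ indices with $\int s_i^{r-1}v_i<2^{1-r}\eta$. Keep $m$ of them and relabel. Let $A_i$ be the set where $i$ is the first index attaining $\max_{j\le m}v_j$. Put
$$u_i=1_{A_i^c}v_i,\qquad w=\sum_{i\le m}u_i,\qquad \lambda_i=\frac12\Big(\frac{u_i}{w}+\frac1m\Big),$$
with $0/0=0$. Since $w=\sum_{j\le m}v_j-\max_{j\le m}v_j\le s_i$,
$$\int_{A_i^c}\lambda_i^{1-r}v_i^r\le2^{r-1}\int w^{r-1}u_i<\eta.$$
Now keep the $\lambda_i$ fixed and approximate the partition by a dyadic one. The strict inequalities persist. ∎

### 2.3. Constructing $\ell_p^m(\ell_2)$

We use [HOS, Proposition 6.7]. It says that for $0\ne v\in V$ there is $(y_n)\subset X$ such that every $\ell_2$-normalized block sequence $(z_n)$ of $(y_n)$ satisfies
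$$\|z_n\|_p\to\gamma_p\|v\|_r^{1/2},\qquad \int_Ff(z_n)\to\int_F\mathbb E_g f(\sqrt v\,g).$$
Here $F$ is any measurable set, $f$ is any bounded continuous function, and $g$ is standard Gaussian.

It follows that $e_n\mapsto y_n$ defines a bounded operator $\ell_2\to X$, and that $(|z_n|^p)$ is uniformly integrable. Hence
$$z_n^2\to v\ \text{ weakly in }L_r,\qquad |z_n|^p\to\gamma_p^pv^r\ \text{ weakly in }L_1.\tag{2.5}$$
This holds for every block sequence. So, against a fixed test function, the convergence is uniform over unit vectors in the tails of $\ell_2$.

**Proposition 2.3.** *There is $K(p,\varepsilon)$ such that $\kappa(X)>K(p,\varepsilon)m^\alpha$ implies alternative (2) of Theorem A.*

*Proof.* Apply Lemma 2.2 with a small $\eta=\eta(p,\varepsilon)<1/2$. By (2.3), $\int_{A_i}v_i^r>1-\eta$. By (2.5) there are operators $J_i:\ell_2\to X$ such that, for all unit vectors $h$,
$$(1-\eta)\gamma_p^p\le\int_{A_i}|J_ih|^p\le(1+\eta)\gamma_p^p,\tag{2.6}$$
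$$\int_{A_i^c}\lambda_i^{1-r}|J_ih|^p\le\eta\gamma_p^p,\qquad \int_{A_i}v_i^{r-1}(J_ih)^2\ge1-\eta.\tag{2.7}$$

Each sequence $(J_ie_n)_n$ is weakly null. After passing to subsequences, we can approximate the $J_i$ as closely as we wish by operators $J_i'$ with the following property. The vectors $J_i'e_n$ use pairwise disjoint sets of Haar functions, and each Haar function used is supported in a single set of the partition.

For $h=(h_i)\in\ell_p^m(\ell_2)$, the functions $z_i=1_{A_i^c}J_i'h_i$ then have disjoint Haar expansions. Unconditionality of the Haar basis, Khintchine's inequality and Hölder's inequality give
$$\Big\|\sum z_i\Big\|_p^p\le C_p\int\Big(\sum z_i^2\Big)^r\le C_p\sum\int\lambda_i^{1-r}|z_i|^p.$$
The weights are bounded. So, for a sufficiently close approximation, (2.7) yields
$$\Big\|\sum1_{A_i^c}J_ih_i\Big\|_p\le C_p\eta^{1/p}\|h\|,\tag{2.8}$$
with a constant independent of $m$. By (2.6), the operator $Jh=\sum J_ih_i$ satisfies
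$$(1-C_p\eta^{1/p})\gamma_p\|h\|\le\|Jh\|_p\le(1+C_p\eta^{1/p})\gamma_p\|h\|.$$

We construct the projection by a change of density, as in [HOS, Theorem 6.8]. Put $D_if=1_{A_i}v_i^{(r-1)/2}f$, so that $\|D_if\|_2\le\|1_{A_i}f\|_p$. By (2.7), $D_iJ_i$ has a left inverse $R_i:L_2\to\ell_2$ of norm at most $(1-\eta)^{-1/2}$. Therefore
$$R:L_p\to\ell_p^m(\ell_2),\qquad Rf=(R_iD_if)_i,$$
has norm at most $(1-\eta)^{-1/2}$, and $R(\sum1_{A_i}J_ih_i)=h$. By (2.8), $\|RJ-I\|\le C_p\eta^{1/p}$.

For small $\eta$, the operator $J$ has distortion at most $1+\varepsilon$, and $J(RJ)^{-1}R$ is a projection onto its range of norm at most $(1+\varepsilon)\gamma_p$. ∎

*Proof of Theorem A.* Propositions 2.1 and 2.3 give the dichotomy. Taking $m=m_\varepsilon(X)+1$ gives the upper bound.

For the lower bound, let $T=(T_1,T_2):\ell_p^m(\ell_2)\to\ell_p\oplus\ell_2$ satisfy $\|Tx\|\ge\|x\|$. Since $\ell_p$ contains no copy of $\ell_2$, the $i$th summand contains an orthonormal sequence $(x_{i,n})_n$ with $T_1x_{i,n}\to0$. Eventually $\|T_2x_{i,n}\|\ge1$. Choose one vector from each sequence so that their images under $T_2$ are almost orthogonal. In the limit, $\sqrt m\le\|T\|m^{1/p}$. Thus (2) implies $c(X)\ge m^\alpha/(1+\varepsilon)$. ∎

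The proof also shows that $c_p\kappa(X)\le c(X)\le C_p\kappa(X)$.

## 3. Two splitting results

For a subspace $X\subset\ell_p\oplus\ell_2$, let $\pi:X\to\ell_2$ denote the second coordinate map.

*Proof of Theorem B.* A subspace of $L_p$ that is a quotient of $\ell_p\oplus\ell_2$ embeds into $\ell_p\oplus\ell_2$ ([JO2]; also [HOS, §7.1]). So assume $X\subset\ell_p\oplus\ell_2$.

Let $Q:\ell_p\oplus\ell_2\to X$ be onto, with $\|Q\|\le1$. Choose $M$ so that every $x\in X$ has a preimage of norm at most $M\|x\|$. Write
$$\pi Q(y,h)=Ky+Dh.$$
By Pitt's theorem, $K:\ell_p\to\ell_2$ is compact.

We claim that the essential spectrum of $|D|=(D^*D)^{1/2}$ misses $(0,1/M)$. Let $a>0$ belong to it. There is an orthonormal sequence $(e_n)$ with $D^*De_n-a^2e_n\to0$. After passing to a subsequence, the $\ell_p$-coordinates of $Q(0,e_n)$ differ from disjointly supported vectors by a norm-null sequence.

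Fix $k$ with $k^{1/p}\le a\sqrt k$, and put $f_j=\sum_{i=1}^ke_{jk+i}$. Then
$$D^*Df_j-a^2f_j\to0,\qquad\limsup_j\|Q(0,f_j)\|\le a\sqrt k.$$
Choose preimages $(y_j,h_j)$ of $Q(0,f_j)$ with norms at most $Ma\sqrt k+o(1)$. Take the inner product of $Df_j=Ky_j+Dh_j$ with the weakly null vectors $Df_j$. Since $K$ is compact,
$$a^2k=a^2\langle h_j,f_j\rangle+o(1)\le Ma^3k+o(1).$$
Hence $a\ge1/M$, proving the claim.

Let $H_1$ be the spectral subspace of $|D|$ for $[1/(2M),\infty)$. Then $D$ is bounded below on $H_1$ and compact on $H_1^\perp$. So $H=Q(0\oplus H_1)$ is closed, and $\pi|_H$ is an isomorphism onto its range. Consequently
$$X=X_0\oplus H,\qquad X_0=\{x\in X:\pi x\perp\pi H\}.$$

Let $P$ be the orthogonal projection onto $(\pi H)^\perp$. Then $P\pi Q$ is compact. Since $Q$ is onto, $P\pi$ is compact, and hence so is $\pi|_{X_0}$. The first coordinate map is therefore bounded below on a finite-codimensional subspace of $X_0$. Thus $X_0$ embeds into $\ell_p$.

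Finally, let $Y$ be an $\mathcal L_s$-subspace of $\ell_s\oplus\ell_2$, and apply the above to $X=Y^*$ with $p=s'$. The summand $X_0$ is infinite-dimensional because $Y$ is not Hilbertian. It is therefore an $\mathcal L_p$-space that embeds into $\ell_p$. Every such space is isomorphic to $\ell_p$ [JZ]. Dualizing completes the proof. ∎

The next result will be our obstruction to unconditional bases.

**Proposition 3.1.** *Suppose that $X\subset\ell_p\oplus\ell_2$ has an unconditional basis and that $\pi:X\to\ell_2$ is onto. Then $\pi$ has a bounded linear right inverse.*

*Proof.* We first record a fact.

$(*)$ If $(z_n)\subset X$ is weakly null and $\pi z_n\to0$, then $Tz_n\to0$ for every operator $T:X\to\ell_2$.

Otherwise a subsequence would satisfy both $\|\sum_{n\le k}z_n\|=O(k^{1/p})$ and $\|\sum_{n\le k}Tz_n\|\ge c\sqrt k$, which is impossible. In particular, every such $T$ is compact on $\ker\pi$.

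Renorm $X$ so that its basis $(x_j)$ is normalized and $1$-unconditional. Let $P_I$ denote the coordinate projections. Choose $M$ so that every $h\in\ell_2$ has a $\pi$-preimage of norm at most $M\|h\|$. Define
$$D\Big(\sum a_jx_j\Big)=(a_j\|\pi x_j\|)_j,\qquad\beta(I)=\|DP_I\|.$$
The operator $D:X\to\ell_2$ is bounded, because
$$\Big\|D\sum a_jx_j\Big\|^2=\mathbb E_\pm\Big\|\pi\sum\pm a_jx_j\Big\|^2.\tag{3.1}$$

*Claim. There are no disjoint finite sets $I_n$ with $\beta(I_n)\to a\in(0,1/M)$.*

Suppose there are. Choose unit vectors $b_n$ supported on $I_n$ with $\|Db_n\|=\beta(I_n)$. By (3.1) we may change signs so that $\|\pi b_n\|\le\beta(I_n)$. Write $b_n=y_n+z_n$, where $\|y_n\|\le M\beta(I_n)$ and $z_n\in\ker\pi$. The sequence $(Dz_n)$ is relatively compact, so $DP_{I_n}z_n=1_{I_n}Dz_n\to0$. Hence
$$\beta(I_n)=\|DP_{I_n}b_n\|\le M\beta(I_n)^2+o(1),$$
a contradiction. This proves the claim.

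Put $I=\{j:\|\pi x_j\|<1/(2M)\}$. Applying the claim to singletons shows that $\|\pi x_j\|\to0$ along $I$, if $I$ is infinite. Moreover,
$$\beta(I\cap[n,\infty))\to0.\tag{3.2}$$
If not, fix $a>0$ smaller than both the limit and $1/M$. Adding an index $j$ increases $\beta$ by at most $\|\pi x_j\|$. Adding indices one at a time therefore produces successive finite sets $I_n\subset I$ with $\beta(I_n)\to a$, contrary to the claim.

Next, $\pi P_I$ is compact. Otherwise there is a normalized block sequence $(b_n)$ supported on $I$ with $\inf\|\pi b_n\|>0$. By (3.1) and (3.2), there is a single diagonal sign operator $\sigma$ with $\pi\sigma b_n\to0$. The sequence $(\sigma b_n)$ is weakly null by reflexivity. Applying $(*)$ with $T=\pi\sigma$ gives $\pi b_n\to0$, a contradiction.

The space $X_1=[x_j:j\notin I]$ is Hilbertian: $D$ gives a lower $\ell_2$-estimate, and type $2$ gives an upper one. The operator $\pi P_{I^c}$ is a compact perturbation of a surjection. Its range $\pi X_1$ is therefore closed and of finite codimension. Since $X_1$ is Hilbertian, $\pi$ has a bounded right inverse on $\pi X_1$. Extend it over a finite-dimensional complement. ∎

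## 4. A finite-dimensional construction

In this section scalars are complex, and finite sets carry their uniform probability measures.

**Proposition 4.1.** *Let $q$ be an odd prime and $k\ge1$. There are a finite set $\Omega$ with $|\Omega|\ge q^{2k+1}$, a Hilbert space $H$, an isometry $U:H\to L_2(\Omega)$, and an operator $A$ on $L_2(\Omega)$ with the following properties, where $\Pi=UU^*$.*

**(a)** *$\|A\|_{2\to2}\le1$, $\ \Pi A=\Pi$, and $\|A-\Pi\|_{2\to2}\le4/q$.*

**(b)** *$\|Af\|_6\le2\|f\|_6+q^3\|f\|_2$ for all $f$.*

**(c)** *Every $h\in H$ equals $U^*f$ for some $f$ with $\|f\|_\infty\le\sqrt2\|h\|$.*

**(d)** *Every linear $R:H\to L_6(\Omega)$ with $U^*R=I$ has norm at least $k^{1/6}$.*

The point is that (a)–(c) do not depend on $k$.

### 4.1. The spectral input

Choose a monic irreducible $g\in\mathbb F_q[t]$ of degree $2k+1$. Put
$$K=\mathbb F_q[t]/(g),\qquad N=|K|=q^{2k+1},\qquad G=SL_2(K).$$
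We identify elements of $K$ with polynomials of degree at most $2k$. Consider the subgroups
$$G_0=SL_2(\mathbb F_q),\qquad G_1=\left\{\begin{pmatrix}a&b+ct\\0&a^{-1}\end{pmatrix}:a\in\mathbb F_q^\times,\ b,c\in\mathbb F_q\right\}.$$
Let $P_if(\gamma)=\mathbb E_{s\in G_i}f(\gamma s)$. These are orthogonal projections on $L_2(G)$. Let $P_G$ be the projection onto the constants.

Let $\mathcal T$ be the $(q+1)$-regular Bruhat–Tits tree of $PGL_2(\mathbb F_q((1/t)))$. Let $\Gamma(g)$ be the kernel of the surjection $SL_2(\mathbb F_q[t])\to G$. Since $\deg g$ is odd, it identifies with the principal congruence subgroup of level $g$ in $PGL_2(\mathbb F_q[t])$. We use the following published theorem.

**Ramanujan bound** (Morgenstern [M1], from Drinfeld's theorem [D]; see also [N]). *Give each vertex of $\Gamma(g)\backslash\mathcal T$ mass equal to the reciprocal of the order of its stabilizer. On the resulting $L_2$-space, the adjacency operator induced from $\mathcal T$ has norm at most $2\sqrt q$ on the orthogonal complement of the functions that are constant on each of the two colour classes.*

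We apply it to the first two layers of the quotient, as in [M2].

**Lemma 4.2.** $\|P_1P_0P_1-P_G\|\le4/(q+1)$.

*Proof.* The group $SL_2(\mathbb F_q[t])$ has a ray $x_0,x_1,\dots$ as a fundamental domain in $\mathcal T$, and the stabilizers of $x_0,x_1$ are $G_0,G_1$ [S, II.1.6]. Both inject into $G$. So the vertices of $\Gamma(g)\backslash\mathcal T$ above $x_0$ and $x_1$ are $G/G_0$ and $G/G_1$, all of mass one. The edges between these layers are $G/(G_0\cap G_1)$. The group $G_0\cap G_1$ has index $q+1$ in $G_0$ and index $q$ in $G_1$.

Let $f=P_0f$ have mean zero. Regard it as a function on the quotient graph supported on $G/G_0$. It is orthogonal to the functions constant on the colour classes. Its image under the adjacency operator equals $qP_1f$ on $G/G_1$. Hence
$$q^2\frac{|G|}{|G_1|}\|P_1f\|_2^2\le4q\frac{|G|}{|G_0|}\|f\|_2^2.$$
Since $|G_1|/|G_0|=q/(q+1)$, we get $\|P_1P_0-P_G\|^2\le4/(q+1)$. Multiplying $P_1P_0-P_G$ by its adjoint gives the result. ∎

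### 4.2. A family of orthonormal bases

We use the standard finite Weyl operators and their joint eigenbases, known as stabilizer bases. For $x=\sum_{j=0}^{2k}x_jt^j\in K$, put $\psi(x)=e^{2\pi ix_{2k}/q}$. This is a nontrivial additive character. On $H=\ell_2(K)$ define
$$W(a,b)h(x)=\psi(bx+ab/2)\,h(x+a).$$
Direct computation gives, for $v,w\in K^2$,
$$W(v)W(w)=\psi\big(\tfrac12\det(v,w)\big)W(v+w),\qquad\operatorname{tr}W(v)=0\quad(v\ne0).$$
Thus the operators $N^{-1/2}W(v)$ form an orthonormal basis for the Hilbert–Schmidt operators on $H$. Expanding in this basis gives
$$\sum_{v\in K^2}|\langle W(v)h,h\rangle|^2=N\|h\|^4,\qquad \mathbb E_wW(w)^*TW(w)=\frac{\operatorname{tr}T}{N}I.\tag{4.1}$$

Call an additive subgroup $L\subset K^2$ *Lagrangian* if $|L|=N$ and $\psi(\frac12\det(v,w))=1$ for all $v,w\in L$. Then $W|_L$ is a representation whose character is that of the regular representation. For each character $\chi\in\widehat L$, the operator
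$$\frac1N\sum_{v\in L}\overline{\chi(v)}W(v)$$
is therefore a rank-one orthogonal projection. Choose a unit vector $e_{L,\chi}$ in its range. These vectors form an orthonormal basis, and each $W(w)$ permutes them up to phases. Taking the trace of a product of two such projections gives
$$|\langle e_{L,\chi},e_{L',\chi'}\rangle|^2\in\{0,\ |L\cap L'|/N\}.\tag{4.2}$$

Define the unitary $U_L:H\to L_2(\widehat L)$ by $U_Lh(\chi)=\sqrt N\langle h,e_{L,\chi}\rangle$. By (4.2), each row and column of the change-of-basis matrix has exactly $N/|L\cap L'|$ nonzero entries, all of equal modulus. Hence
$$\|U_LU_{L'}^*\|_{\infty\to\infty}=\Big(\frac N{|L\cap L'|}\Big)^{1/2},\qquad \|U_Le_{L',\chi'}\|_6^6=|L\cap L'|^2.\tag{4.3}$$
For $v\in L$ we have $\langle W(v)h,h\rangle=\mathbb E_\chi\chi(v)|U_Lh(\chi)|^2$. Parseval's identity gives
$$\|U_Lh\|_4^4=\sum_{v\in L}|\langle W(v)h,h\rangle|^2.\tag{4.4}$$

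Now put
$$S=\{(a,b)\in K^2:\deg a\le k,\ \deg b<k\}.$$
It has $N$ elements, and determinants of pairs of its elements have degree less than $2k$. So $S$ is Lagrangian, as is $\gamma S$ for every $\gamma\in G$, acting on column vectors.

The group $G_1$ preserves $S$. The group $G_0$ preserves $S'=\{(a,b):\deg a,\deg b<k\}$, which has index $q$ in $S$. If $s=g_1g_0g_1'\in G_1G_0G_1$, then both $S$ and $sS$ contain $g_1S'$. Therefore
$$|\gamma S\cap\gamma sS|\ge N/q\qquad(\gamma\in G,\ s\in G_1G_0G_1).\tag{4.5}$$

### 4.3. Proof of Proposition 4.1

Let $\Omega=\{(\gamma,\chi):\gamma\in G,\ \chi\in\widehat{\gamma S}\}$. Write $f_\gamma=f(\gamma,\cdot)$ and $U_\gamma=U_{\gamma S}$. Define
$$(Uh)_\gamma=U_\gamma h,\qquad (Af)_\gamma=\mathbb E_s\,U_\gamma U_{\gamma s}^*f_{\gamma s},$$
where $s=g_1g_0g_1'$ has independent uniform factors in $G_1,G_0,G_1$. Then $U$ is an isometry, and $U^*f=\mathbb E_\gamma U_\gamma^*f_\gamma$.

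**Proof of (a).** The map $f\mapsto(U_\gamma^*f_\gamma)_\gamma$ is a unitary from $L_2(\Omega)$ onto $L_2(G;H)$. It carries $A$ to $P_1P_0P_1\otimes I$ and $\Pi$ to $P_G\otimes I$. Apply Lemma 4.2.

**Proof of (c).** The group $G$ is transitive on $K^2\setminus\{0\}$. So for $\|h\|=1$, (4.1) and (4.4) give
$$\|Uh\|_4^4=1+\frac{N-1}{N^2-1}(N-1)\le2.\tag{4.6}$$
By Hölder's inequality, $\|h'\|\le\sqrt2\|Uh'\|_1$ for every $h'\in H$. The functional $Uh'\mapsto\langle h',h\rangle$ therefore extends to $L_1(\Omega)$ with norm at most $\sqrt2\|h\|$. This is (c).

**Proof of (b).** By (4.3) and (4.5),
$$\|A\|_{\infty\to\infty}\le\sqrt q.$$
Let $F\subset\Omega$ have measure at most $q^{-4}$. By (4.6) and Hölder's inequality, $\|1_FUh\|_2\le(2/q)\|h\|$. Hence $\|\Pi1_F\|_{2\to2}=\|1_F\Pi\|_{2\to2}\le2/q$, and (a) gives $\|A1_F\|_{2\to2}\le6/q$. By the Riesz–Thorin theorem,
$$\|A1_F\|_{6\to6}\le(6/q)^{1/3}(\sqrt q)^{2/3}=6^{1/3}<2.$$
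Given $f$, take $F=\{|f|>q^2\|f\|_2\}$, which has measure at most $q^{-4}$. Then
$$\|Af\|_6\le\|A1_Ff\|_6+\|A1_{F^c}f\|_\infty\le2\|f\|_6+q^{5/2}\|f\|_2.$$

**Proof of (d).** Write $(Rh)_\gamma=U_\gamma R_\gamma h$, where $R_\gamma$ acts on $H$. The condition $U^*R=I$ says that $\mathbb E_\gamma R_\gamma=I$. So $c_\gamma=N^{-1}\operatorname{tr}R_\gamma$ has mean one, and $\mathbb E_\gamma|c_\gamma|^6\ge1$.

Each $W(w)$ is an isometry for the norm $h\mapsto\|U_\gamma h\|_6$. By (4.1) and convexity, every unit vector $h$ satisfies
$$\mathbb E_\gamma|c_\gamma|^6\|U_\gamma h\|_6^6\le\mathbb E_w\mathbb E_\gamma\|U_\gamma R_\gamma W(w)h\|_6^6\le\|R\|^6.$$

Each of the $N+1$ one-dimensional $K$-subspaces $L\subset K^2$ is Lagrangian. Take $h=e_{L,1}$, use (4.3), and average over these lines. Since $G$ permutes them, we obtain
$$\|R\|^6\ge\frac1{N+1}\sum_L|S\cap L|^2.\tag{4.7}$$

Let $\nu_j$ count the coprime polynomial pairs $(a,b)$ with $a$ monic of degree $j$ and $\deg b<j$. Sorting all such pairs, coprime or not, by their monic greatest common divisor gives $q^{2j}=\sum_{i=0}^jq^i\nu_{j-i}$. Thus
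$$\nu_j=(q-1)q^{2j-1}\qquad(j\ge1).$$

The coprime pairs with $1\le j\le k$ span distinct $K$-lines. Indeed, $ab'-a'b$ has degree less than $\deg g$, so it vanishes in $K$ only if it vanishes as a polynomial. The line through a pair of degree $j$ contains the $q^{k-j+1}$ points $(ca,cb)\in S$ with $\deg c\le k-j$. By (4.7),
$$\|R\|^6\ge\frac1{N+1}\sum_{j=1}^k(q-1)q^{2j-1}q^{2(k-j+1)}=\frac{k(q-1)N}{N+1}\ge k.$$
This proves Proposition 4.1. ∎

The last count is a function-field analogue of the logarithmic growth of the sixth moment of quadratic Weyl sums, which appears in Bourgain's work [B].

## 5. Proof of Theorem C

Choose odd primes $q_n\ge2^{n+2}$, and put
$$\tau_n=q_n^3,\qquad k_n=(n\tau_n)^6.$$
Let $\Omega_n,H_n,U_n,\Pi_n,A_n$ be given by Proposition 4.1 for $q_n,k_n$. For a function $f$ on $\Omega_n$, write $|f|_n=\tau_n\|f\|_2$. Define spaces $Y$ and $Z$ of sequences $f=(f_n)$ by the norms
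$$\|f\|_Y=\max\Big\{\Big(\sum\|f_n\|_6^6\Big)^{1/6},\Big(\sum|f_n|_n^2\Big)^{1/2}\Big\},$$
$$\|f\|_Z=\Big(\sum\big(\|f_n\|_6^6+|f_n|_n^6\big)\Big)^{1/6}.$$
We regard these as real spaces. Splitting each coordinate into its real and imaginary parts changes the norms only by absolute factors.

**The ambient space.** The space $Y$ is a Rosenthal space $X_{6,w}$. Its weights on the $n$th block equal $\tau_n|\Omega_n|^{-1/3}\le1/q_n$. They tend to zero, and the sum of their cubes diverges. So $Y\simeq X_6$.

The space $Z$ is isomorphic to an $\ell_6$-sum of finite-dimensional Rosenthal spaces. It is therefore isomorphic to a complemented subspace of $L_6$, and it embeds into $\ell_6$. By [JZ], $Z\simeq\ell_6$. Adjoining to $w$ a sequence of weights with summable cubes adds a summand $\ell_6$, so
$$Y\oplus Z\simeq X_6.$$

**The projection.** The inclusion $Y\to Z$ is bounded. By (a) and (b), the diagonal operator $A=(A_n)$ is bounded on both $Y$ and $Z$. By (a),
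$$A_n-A_n^2=(A_n-\Pi_n)(I-A_n),\qquad\|A_n-A_n^2\|_{2\to2}\le2^{1-n}.$$
Consequently $A-A^2$ maps $Z$ boundedly into $Y$. The $6$-norm part is controlled by boundedness on $Z$, and the $2$-norm part by
$$\sum_n|(A_n-A_n^2)z_n|_n^2\le\sum_n4^{1-n}\|z\|_Z^2.$$

We now use the matrix device, familiar from $K$-theory, that turns an idempotent modulo an ideal into an exact idempotent. The operator
$$\mathcal P=\begin{pmatrix}A&A-A^2\\ I&I-A\end{pmatrix}$$
is bounded on $Y\oplus Z$. It sends $(y,z)$ to $(Ax,x)$, where $x=y+(I-A)z$. It also fixes every pair $(Ax,x)$ that belongs to $Y\oplus Z$. Thus $\mathcal P$ is a projection, and its range identifies with
$$X=\{x\in Z:Ax\in Y\},\qquad\|x\|_X=\max\{\|x\|_Z,\|Ax\|_Y\}.$$
So $X$ is isomorphic to a complemented subspace of $X_6$.

**A surjection onto Hilbert space.** Let $\mathcal H=(\sum H_n)_2$ and put
$$\pi x=(\tau_nU_n^*x_n)_n.$$
By (a), $\sum|(A_n-\Pi_n)x_n|_n^2\le\|x\|_Z^2$. Also $|\Pi_nx_n|_n=\|\tau_nU_n^*x_n\|$. Hence
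$$X=\{x\in Z:\pi x\in\mathcal H\},$$
with norm equivalent to $\max\{\|x\|_Z,\|\pi x\|\}$. The map $x\mapsto(x,\pi x)$ therefore realizes $X$ as a subspace of $Z\oplus\mathcal H\simeq\ell_6\oplus\ell_2$, with second coordinate map $\pi$.

This map $\pi$ is onto. Given $(h_n)\in\mathcal H$, property (c) provides $x_n$ with
$$\tau_nU_n^*x_n=h_n,\qquad\|x_n\|_\infty\le\sqrt2\,\|h_n\|/\tau_n.$$
Both $\|x_n\|_6$ and $|x_n|_n$ are at most $\sqrt2\|h_n\|$. Thus $x=(x_n)$ belongs to $X$, and $\pi x=(h_n)$.

**There is no bounded linear right inverse.** Suppose $R:\mathcal H\to X$ is one. Replacing it by $h\mapsto\frac12(Rh-iR(ih))$, we may assume that it is complex linear. For $h\in H_n$, put $R_nh=\tau_n(Rh)_n$. Then $U_n^*R_n=I$, so (d) gives
$$n\tau_n=k_n^{1/6}\le\|R_n:H_n\to L_6(\Omega_n)\|\le\tau_n\|R\|$$
for every $n$. This is impossible.

By Proposition 3.1, $X$ has no unconditional basis. In particular, it is an $\mathcal L_6$-space isomorphic to none of $\ell_6$, $\ell_6\oplus\ell_2$, $X_6$. Its dual is isomorphic to a complemented subspace of $L_{6/5}$, and by reflexivity it has no unconditional basis either. ∎

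The same example works over $\mathbb C$, since a complex unconditional basis $(x_j)$ would give the real unconditional basis $(x_j,ix_j)$.
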